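\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\In}[1]{\langle #1\rangle}
\DeclareMathOperator{\size}{size}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{A Hardy field extension of the Green--Tao theorem}
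\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2008 Frantzikinakis and Wierdl showed that Szemer\'edi's theorem holds with common difference $[a(n)]$ whenever $a$ belongs to a Hardy field and grows strictly between two consecutive powers of $x$. They conjectured that the primes contain arbitrarily long progressions with such differences. We prove this, with an asymptotic formula, and also for dense subsets of the primes in every dimension. The source of these results is a uniform estimate: for any number of commuting transformations, the multiple ergodic average along $[a(n)]$, $n\le N$, differs from a weighted average along the integers by $O(\exp(-(\log N)^\gamma))$. The same estimate carries quasipolynomial bounds for progressions and corners, and Bourgain's pointwise double recurrence theorem, over to $[n^c]$ for every non-integer $c>1$. The proof combines an induction on scales for box norms, a degree lowering argument with nilsequence weights, and quantitative equidistribution on nilmanifolds.
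\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}
\subsection{Introduction}
Green and Tao (\cite{GT1}) proved that for every $\ell\in\N$ the primes contain patterns
\begin{equation}\label{E:AP}
\{m,m+d,\ldots,m+\ell d\},\qquad d\neq0,
\end{equation}
and Tao and Ziegler (\cite{TZ}) showed that $d$ can be a value of any non-constant integer polynomial vanishing at $0$. For dense sets of integers many other differences are available. Frantzikinakis and Wierdl (\cite{FW}) showed that one can take $d=[n^{\sqrt2}]$, $d=[n^2\log n]$, or $d=[a(n)]$ for any $a$ in the class defined below. Their Conjecture~B asks for the same conclusion in the primes.

The qualitative theory has grown considerably since then. Frantzikinakis (\cite{F2}) proved mean convergence of the associated averages for one transformation. Several Hardy sequences are treated in \cite{BMR} and \cite{DKKST}, and Frantzikinakis and Kuca (\cite{FK2}) handled two commuting transformations with the same iterate $[a(n)]$. These arguments give no rate, so they do not reach the primes, density bounds, or pointwise convergence. In those three directions the closest results are due to Daskalakis (\cite{D1}, \cite{D2}). They concern patterns with three points and the sequences $[n^c]$ with $1<c<23/22$, or sequences of similar growth; see also \cite{Mo} for polynomials of distinct degrees in $[n^c]$. When $c$ is close to $1$ the range of $[n^c]$ can be treated as a Gowers uniform set, but for large $c$ it is far too thin for this.

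In this article we obtain a quantitative result for all lengths, all dimensions, and all exponents. Recall that a \emph{Hardy field} is a field of germs at $+\infty$ of real functions that is closed under differentiation. We write $\H$ for the union of all Hardy fields, and $a\prec b$ if $a(x)/b(x)\to0$.

\begin{definition}
A function $a\in\H$ is \emph{admissible} if it is positive and $x^k\prec a(x)\prec x^{k+1}$ for some $k\in\N$. We take $a$ to be continuous on $[0,\infty)$ and put $c=\lim_{x\to\infty}\log a(x)/\log x$, so that $c\geq1$.
\end{definition}

Examples are $x^c$ for non-integer $c>1$, $x\log x$, $x^3/\log\log x$, and $\log\Gamma(x+3)$.

\subsection{Results in combinatorial language}
Let $\PP$ be the set of primes and $\Lambda$ the von Mangoldt function. Given distinct non-zero $v_1,\ldots,v_\ell\in\Z^D$, a \emph{pattern with difference $y\in\N$} is a set $\{m,m+yv_1,\ldots,m+yv_\ell\}$ with $m\in\Z^D$.

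\begin{theoremA}
Let $a$ be admissible and $\ell\in\N$.

$(i)$ We have
$$
\lim_{N\to\infty}\frac1{N a(N)}\sum_{n\le N}\sum_{m\le a(N)}\prod_{j=0}^\ell\Lambda(m+j[a(n)])=\mathfrak S,
$$
where
$\mathfrak S=\prod_{p\le \ell}\frac1p\big(\frac p{p-1}\big)^\ell\prod_{p>\ell}\big(1-\frac\ell p\big)\big(\frac p{p-1}\big)^\ell>0$.

$(ii)$ For all $v_1,\ldots,v_\ell$, every subset of $\PP^D$ with positive relative upper density contains a pattern with difference $[a(n)]$ for infinitely many $n\in\N$.
\end{theoremA}

\begin{remarks}
$\bullet$ This proves Conjecture~B of \cite{FW} for every function covered by the main theorem of \cite{FW}. That theorem also allows $k=0$ and negative $a$. If $k=0$, then $|[a(n)]|$ takes all large integer values and \cite{GT1} applies. The sign of $a$ plays no role in the proof of $(ii)$.

$\bullet$ The conjecture mentions in parentheses a wider class, containing functions such as $x^2+\log x$. We do not treat that class.
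\end{remarks}

Fix $v_1,\ldots,v_\ell$. Let $\delta(Y)$ be the largest density of a subset of $\{1,\ldots,[Y]\}^D$ that contains no pattern. Let $\delta_a(Y)$ be the same quantity when only the non-zero differences $[a(n)]$ are forbidden. Clearly $\delta\le\delta_a$.

\begin{theoremB}
Let $a$ be admissible.

Then there exists $\gamma>0$ such that $\delta_a(Y)\le4\,\delta\big(\exp((\log Y)^\gamma)\big)$ for all sufficiently large $Y$.
\end{theoremB}

\begin{remarks}
$\bullet$ Bounds of the shape $\exp(-(\log Y)^{\gamma})$ therefore pass from $\delta$ to $\delta_a$, with a new $\gamma>0$. They are known for three-term progressions (\cite{KM}) and for corners (\cite{JLLOS}). Behrend's construction shows that this shape is optimal.

$\bullet$ For progressions of any length, \cite{LSS2} gives $\delta_a(Y)\ll\exp(-(\log\log Y)^{\gamma})$, and the recent preprint \cite{O1} gives $\delta_a(Y)\ll\exp(-(\log Y)^{\gamma})$. With the latter bound, every $E\subset\N$ with $\sum_{m\in E}1/m=\infty$ contains patterns \eqref{E:AP} of every length with $d=[a(n)]$.
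\end{remarks}

\subsection{Results in ergodic language}
A \emph{system} is a probability space together with commuting invertible measure preserving transformations $T_1,\ldots,T_\ell$. All the other theorems are deduced from the next one, which is our main result.

\begin{theoremC}
Let $a$ be admissible and $\ell\in\N$.

Then there exist $C,\gamma>0$ such that for every system, all measurable $f_1,\ldots,f_\ell$ bounded by $1$, and every $N\in\N$,
\begin{equation}\label{E:main}
\Big\Vert\frac1N\sum_{n=1}^N\prod_{j=1}^\ell T_j^{[a(n)]}f_j-\frac1N\int_0^N\prod_{j=1}^\ell T_j^{[a(t)]}f_j\,dt\Big\Vert_{L^2}\le C\exp(-(\log N)^\gamma).
\end{equation}
\end{theoremC}

The integral is a weighted average of $\prod_jT_j^yf_j$ over \emph{all} integers $y$ up to $a(N)$, so it no longer involves a sparse sequence. The applications depend on two features of the error: it is independent of the system, and it is smaller than every power of $1/\log N$.

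\begin{theoremD}
Let $a$ be admissible and let $f_1,\ldots,f_\ell$ be bounded functions on a system.

Then for almost every $x$, the averages
$$
\frac1N\sum_{n=1}^N\prod_{j=1}^\ell f_j(T_j^{[a(n)]}x)\qquad\text{and}\qquad\frac1N\sum_{n=1}^N\prod_{j=1}^\ell f_j(T_j^nx)
$$
either both diverge or converge to the same limit.
\end{theoremD}

\begin{remarks}
$\bullet$ By Bourgain's theorem (\cite{Bo}), the averages of $f(T^{r[a(n)]}x)\,g(T^{s[a(n)]}x)$ converge almost everywhere for all $r,s\in\Z$ and bounded $f,g$. For $a(x)=x^c$ with $1<c<23/22$ and $(r,s)=(1,-1)$ this was proved in \cite{D1}.

$\bullet$ With the preprint \cite{O2} one gets almost everywhere convergence for every $\ell$ when $T_j=T^j$ and $T$ is mixing.
\end{remarks}

We prove Theorem~C by induction on $\ell$, allowing the averages to carry a nilsequence weight that depends arbitrarily on the point $x$. There are three steps.

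$(i)$ For $\ell=0$ only the weight is present. We realize it as a curve of controlled speed on a nilmanifold and use Leng's equidistribution theorem (\cite{L}).

$(ii)$ We control the averages by box norms in the coordinate directions. Bergelson's PET induction (\cite{Be}) sees only the last significant Taylor coefficient of $a$, and so produces boxes that can be much shorter than the gaps of $[a(n)]$. We enlarge them to almost the full length $a(N)$ by an induction on scales.

$(iii)$ We remove the superfluous directions one at a time. The order is chosen so that each obstruction can be absorbed in the one weight that is already present. For this reason the one-dimensional inverse theorem of Leng, Sah, and Sawhney (\cite{LSS1}) suffices for all $\ell$.

Step $(iii)$ builds on the degree lowering method of Peluse and Prendiville (\cite{PP}), on replacing functions by dual functions (``stashing'' in \cite{Ma}), and on passing seminorm control from one function to another as in \cite{FK1}, \cite{FK2}. Comparisons between sparse and linear counts were obtained for integer polynomial differences in \cite{PSS} and \cite{AS} (progressions) and in \cite{KKL} (corners).

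\subsection{Structure of the article}
Section~\ref{S:back} contains background material. Section~\ref{S:equi} carries out step $(i)$. In Section~\ref{S:main} we carry out step $(iii)$ and prove Theorem~C, assuming the result of step $(ii)$, which is proved in Section~\ref{S:PET}. Theorems~A, B, and D are deduced in Section~\ref{S:apps}.

\subsection{Further directions}
Sections~\ref{S:equi} and \ref{S:PET} use that every derivative of $a$ has the size suggested by $x^c$. This fails for $x^2+\sqrt x$, for which we still expect Theorem~C to hold. The shape of our error term comes from the inverse theorem, and we know of no matching example.

\begin{problem}
Can the right side of \eqref{E:main} be replaced by $CN^{-\gamma}$?
\end{problem}

\subsection{Notational conventions}
We write $[x]$ and $\{x\}$ for the integer and fractional parts of $x$, $\norm x$ for its distance to $\Z$, $\In R=\{1,\ldots,[R]\}$, $Tf=f\circ T$, and $\partial_h\phi(t)=\phi(t+h)-\phi(t)$. Averages are denoted by $\E$, complex conjugation by $\mathcal C$, and the standard basis vectors by $e_j$. Distances between measures are in total variation.

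\section{Background on box norms and nilsequences}\label{S:back}
\subsection{Asymptotic conventions}
In Sections~\ref{S:back}--\ref{S:PET} we fix an admissible $a$ and a non-principal ultrafilter on $\N$. Objects may depend on $N$ unless they are called \emph{fixed}. Degrees, numbers of functions, lengths of lists, and $\eps$ are always fixed. Limits are taken along the ultrafilter, and statements need only hold for a set of $N$ belonging to it. \emph{Bounded} means $O(1)$.

A number $Q$ is \emph{negligible} if $|Q|\le\exp(-(\log N)^\gamma)$ for some fixed $\gamma>0$, and \emph{large} otherwise. It is \emph{tame} if $|Q|\le\exp((\log N)^\gamma)$ for every fixed $\gamma>0$. A family is tame if it has a common tame bound.

We use the following principle without comment. Let $Q_h,Q_h'\ge0$ be bounded, and suppose that for every choice $h=h_N$ the largeness of $Q_h$ implies that of $Q_h'$. If $\E_hQ_h$ is large, then so is $\E_hQ'_h$. Indeed, the set where $Q_h\ge\frac12\E_h Q_h$ has large measure, and we can choose $h$ in it that nearly minimizes $Q_h'$.

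For $0<\eps<1$, an \emph{$\eps$-interval} is an interval $I=[n_0,n_0+L)\subset[N,2N]$ with $n_0\in\N$ and $L=[N^{1-\eps}]$. Let $\mu_I$ be the distribution of $[a(n)]$ for a uniform integer $n\in I$, let $\lambda_I$ be that of $[a(t)]$ for a uniform real $t\in I$, and put
$$\nu_I=\mu_I-\lambda_I.$$
If $\eps'>\eps$, then $I$ can be tiled by $\eps'$-intervals, up to a negligible proportion.

\subsection{Box norms}
Let $X$ be a compact abelian group and $J=(\rho_1,\ldots,\rho_s)$ a list of probability measures on it. We write $h\sim J$ if $h=(h_i^0,h_i^1)_{i\le s}$ has independent entries and $h_i^0,h_i^1$ have law $\rho_i$. Put $h^\omega=\sum_ih_i^{\omega_i}$ for $\omega\in\{0,1\}^s$, and
$$
\Delta_hf(x)=\prod_\omega\mathcal C^{|\omega|}f(x+h^\omega),\qquad\norm f_J^{2^s}=\E_{h\sim J}\int\Delta_hf\,dx.
$$
For the empty list $\Delta_hf=f$. We write $J\cup K$ for the concatenation of lists, and $v\In R$ for the law of $mv$ with $m$ uniform in $\In R$. The following facts about non-empty lists are standard.

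(B1) $\norm\cdot_J$ is a seminorm. It is unchanged by translating or conjugating $f$ and by reordering $J$. Moreover $|\int f|\le\norm f_J\le\norm f_{J\cup K}$, and
$$\norm f_{J\cup K}^{2^{|J|+|K|}}=\E_{h\sim J}\norm{\Delta_hf}_K^{2^{|K|}}.$$

(B2) $\big|\E_{h\sim J}\int\prod_\omega\mathcal C^{|\omega|}f_\omega(x+h^\omega)\,dx\big|\le\prod_\omega\norm{f_\omega}_J$.

(B3) If $f$ is bounded, $\norm f_J$ is large, and $\rho_i*\rho-\rho_i$ is negligible, then the norm stays large when $\rho_i$ is replaced by $\rho$. (By (B1) this reduces to $s=1$, where convolution with $\rho$ is a contraction of $L^2$.)

Let $\G_J(g;f)$ be the average in (B2) with $f_0=g$ and $f_\omega=f$ for $\omega\ne0$. The next lemma is a variant of the dual--difference interchange of \cite{PP}. It keeps $\Delta_hF$ at all vertices but one, which will let us return to $F$ afterwards.

\begin{lemma}\label{L:swap}
Let $F=\E_yV_y$ be an average of bounded functions, and let $K$ be non-empty.

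Then for every list $J$,
$$\norm F_{J\cup K}^{2^{|J|+|K|}}\le\E_{h\sim J}\,\G_K(\E_y\Delta_hV_y;\,\Delta_hF).$$
\end{lemma}
\begin{proof}
For empty $J$ this is an equality. Otherwise, for $b\sim K$ write $\Delta_bF=F(\cdot+b^0)\,G_b$, where $G_b$ is the product over the non-zero vertices. By (B1) and convexity, the left side is
$$
\E_b\norm{F(\cdot+b^0)G_b}_J^{2^{|J|}}\le\E_b\E_y\norm{V_y(\cdot+b^0)G_b}_J^{2^{|J|}}.
$$
Expanding the last norm gives the right side.
\end{proof}

\begin{lemma}\label{L:linear}
Let $g,g_1,\ldots,g_r$ be bounded and suppose that
$$\E_{m\in\In L}\Big|\int g(x)\prod_{i=1}^rg_i(x+mv_i)\,dx\Big|$$
is large. Let $J=(v_i\In{H_i})_{i\le r}$, where $H_i\geq1$ and $H_i/L$ is negligible.

Then $\E_{h\sim J}|\int\Delta_hg|$ is large.
\end{lemma}
\begin{proof}
Replace the absolute value by a unimodular factor and translate $x$ by $-mv_r$. Replace $m$ by $m-h$, average over $h\in\In{H_r}$, and remove $g_r$ by the Cauchy--Schwarz inequality in $(x,m)$. On average over $h^0,h^1$ we obtain the hypothesis for $v_1,\ldots,v_{r-1}$, with $g(\cdot+h^0v_r)\bar g(\cdot+h^1v_r)$ in place of $g$ and with new bounded $g_i$. Now iterate.
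\end{proof}

\subsection{Nilsequences}
We use filtered nilmanifolds $G/\Gamma$, Mal'cev bases, complexity, and the right invariant metric as in \cite[Section~2]{L}. Groups are connected and simply connected, and $G_{(i)}$ is the lower central series. A nilmanifold is \emph{tame} if it has fixed degree, dimension at most $(\log N)^{o(1)}$, and tame complexity. A nilsequence $F(g(n)\Gamma)$ on it is \emph{tame} if $F$ is bounded and has tame Lipschitz norm.

The following operations cost $M^{O(m^{O(1)})}$ in dimension $m$ when all other parameters are at most $M$, so they preserve tameness (\cite[Appendix~A]{GT4}, \cite[Appendices~A and B]{L}).

(N1) We can form products, and pass to subgroups and quotients defined by rational vectors of tame height. Suppose that a basis of the Lie algebra has rational structure constants of tame height, and that $Q\Z^m\subset\log\Gamma\subset Q^{-1}\Z^m$ in this basis for a tame $Q\in\N$. Then a rational change of basis of tame height gives a Mal'cev basis adapted to the lower central series.

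(N2) Every element of $G$ is $g_0\gamma_0$, where $\gamma_0\in\Gamma$ and $g_0$ has bounded coordinates. Left translation by $g_0$ has tame Lipschitz constant on $G/\Gamma$.

(N3) Let $G$ have step $s$ and let $\delta$ be large. A function of tame Lipschitz norm is uniformly within $\delta$ of a sum of tamely many functions $F$ of tame Lipschitz norm, each having a \emph{vertical frequency} $\xi$ of tame size. This means that $F(zx)=e^{2\pi i\xi(z)}F(x)$ for $z\in G_{(s)}$.

If $\log g(n)$ is a polynomial of degree at most $r$, then $g$ is a polynomial sequence for the filtration $G_i=G_{(\lceil i/r\rceil)}$, $i\geq1$. We need two deep results, which we state in our conventions.

\begin{theorem}[{\bf Leng, Sah \& Sawhney} {\cite[Theorem~1.2 and Appendix~B]{LSS1}}]\label{T:LSS}
Let $d\in\N$ and let $f$ be bounded on $\In R$.

Then the Gowers norm $\norm f_{U^{d+1}\In R}$ is large if and only if $\E_{n\in\In R}f(n)\psi(n)$ is large for some tame nilsequence $\psi$ of degree at most $d$.
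\end{theorem}

Explicitly, a norm of size $\delta$ gives dimension $\log(1/\delta)^{O_d(1)}$, while the complexity, the Lipschitz norm, and the reciprocal of the correlation are at most $\exp(\log(1/\delta)^{O_d(1)})$.

\begin{theorem}[{\bf Leng}~\cite{L}]\label{T:Leng}
Let $F(g(n)\Gamma)$ be a tame nilsequence on a group of step $s$, where $F$ has a non-zero vertical frequency $\xi$ of tame size. Suppose that $1/L$ is negligible and $\E_{n\in\In L}F(g(n)\Gamma)$ is large.

Then there exist horizontal characters $\eta_1,\ldots,\eta_r\colon G\to\R$ of tame size such that the norms $\norm{\eta_i\circ g}_{C^\infty[L]}$ are tame and $\xi$ vanishes on $G^*_{(s)}$, where $G^*=\bigcap_i\ker\eta_i$.
\end{theorem}

Here $r\le\dim G$, and $\norm{\sum_j\alpha_j\binom nj}_{C^\infty[L]}=\max_{j\ge1}L^j\norm{\alpha_j}$.

\section{An equidistribution result on nilmanifolds}\label{S:equi}
\subsection{Result and idea of the proof}
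The next result is a local and quantitative relative of the equidistribution theorems in \cite{F1}.

\begin{proposition}\label{P:equi}
Let $d\in\N$ and let $\eps$ be small enough in terms of $a$ and $d$. Let $I$ be an $\eps$-interval and $\psi$ a tame nilsequence of degree at most $d$.

$(i)$ The sum $\sum_y\nu_I(y)\psi(y)$ is negligible.

$(ii)$ If $f$ is bounded and $\E_{n\in I}f(n)\psi([a(n)])$ is large, then $\norm f_{U^r(I)}$ is large, where $r$ depends only on $a,d,\eps$.
\end{proposition}

The restriction on $\eps$ cannot be dropped, since on $a(I)$ the inverse function of $a$ is close to a polynomial of degree about $1/\eps$. We shall show that for small $\eps$ the characters in Theorem~\ref{T:Leng} vary slowly as \emph{real valued} functions. They then cannot distinguish a sum from an integral, and we can lower the step.

\subsection{Some basic estimates}
Put $q=[c]+1$.

\begin{lemma}\label{L:hardy}
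$(i)$ For every $r\ge0$ we have $|a^{(r)}(x)|=x^{c-r+o(1)}$ and $xa^{(r+1)}(x)/a^{(r)}(x)\to c-r$ as $x\to\infty$.

$(ii)$ Let $p(y)=\sum_{m=0}^Dp_my^m$ be a real polynomial, $B=\max_{m\ge1}|p_m|N^{cm}$, $\theta\in[0,1]$, and $\phi(t)=p(a(t+\theta))$. Then for every $\eps$-interval $I$,
$$BN^{-q-D\eps-o(1)}\le\max_{n\in I}|\partial_1^q\phi(n)|\le BN^{-q+o(1)}.$$
\end{lemma}
\begin{proof}
Let $b\in\H$ satisfy $|b(x)|=x^{\beta+o(1)}$. L'Hospital's rule gives $xb'/b\to\beta$. Since $xu'\to0$ for every $u\in\H$ with a finite limit, induction gives
\begin{equation}\label{E:falling}
x^rb^{(r)}(x)/b(x)\to\beta(\beta-1)\cdots(\beta-r+1).
\end{equation}

$(i)$ If $\beta\ne0$, then $|b'|=x^{\beta-1+o(1)}$. The case $\beta=0$ arises only for $b=a^{(c)}$ with $c\in\N$. Then $b\sim c!\,a/x^c$ tends to $0$ or $\infty$, so $b'/b$ is not integrable. Hence $b'/b\succ x^{-1-\delta}$ for every $\delta>0$, and again $|b'|=x^{-1+o(1)}$.

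$(ii)$ The function $b_m=(a^m)^{(q)}$ has modulus $x^{cm-q+o(1)}$, by $(i)$ if $m=1$ and by \eqref{E:falling} if $m\ge2$. This gives the upper bound. Let $B'=\max_{m\geq1}|p_mb_m(n_0+\theta)|=BN^{-q+o(1)}$. The exponents $cm-q$ are distinct, so the limits \eqref{E:falling} for $b_1,\ldots,b_D$ and $0\le r<D$ form an invertible matrix. Hence $|\phi^{(q+r)}(n_0)|\gg B'N^{-r}$ for some $r<D$. This persists on $I$, because $|\phi^{(q+r+1)}|\ll B'N^{-r-1}$ there. For $H=[L/(2D)]$ the mean value theorem gives $|\partial_H^r\partial_1^q\phi(n_0)|\gg B'(H/N)^r$, and the lower bound follows.
\end{proof}

By $(i)$, the measure $\lambda_I$ differs negligibly from the uniform measure on an interval of $N^{c-\eps+o(1)}$ integers. Also, on $I$ the function $a(t+\theta)$ is within $N^{-q-1}$ of a Taylor polynomial whose degree depends only on $a$ and $\eps$.

\subsection{Curves of tame speed}
A \emph{nilcurve of type $(s,D)$} on a real interval is a function $\Phi(y)=F(g(y)\Gamma)$ with the following properties. The nilmanifold is tame and has step at most $s$. The function $F$ is bounded and has tame Lipschitz norm. The map $\log g$ is a polynomial of degree at most $D$, and the velocity $g'(y)g(y)^{-1}$ has tame coordinates throughout the interval. The velocity is a polynomial of bounded degree, so it is also tame on the concentric interval of triple length.

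\begin{lemma}\label{L:curve}
Let $\eps$ be small enough in terms of $a,s,D$, let $I$ be an $\eps$-interval, and let $\Phi$ be a nilcurve of type $(s,D)$ on $a(I)$.

Then $\E_{n\in I}\Phi(a(n+\theta))-\E_{n\in I}\Phi(a(n))$ is negligible, uniformly for $\theta\in[0,1]$.
\end{lemma}
\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Suppose that the difference is large. By (N3) we can assume that $F$ has a vertical frequency $\xi$ of tame size. If $\xi=0$ we pass to $G/G_{(s)}$ and contradict the induction hypothesis, so let $\xi\ne0$.

One of the two averages is large; let $\theta'\in\{0,\theta\}$ be its shift. Replace $a(n+\theta')$ by its Taylor polynomial and apply Theorem~\ref{T:Leng}. We obtain characters $\eta_i$, which we can take linearly independent, and the group $G^*$. Let $p$ be one of the polynomials $\eta_i\circ g$, and define $B$ and $\phi$ as in Lemma~\ref{L:hardy} with the shift $\theta'$. Since $g$ has tame velocity, $p'$ is tame near $a(I)$. The bound on the $C^\infty[L]$ norm therefore gives
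\begin{equation}\label{E:mod1}
\norm{\partial_1^q\phi(n)}\le L^{-q}N^{o(1)}\qquad(n\in I).
\end{equation}
The interval $a(I)$ has length $N^{c-\eps+o(1)}$ and lies at distance $N^{c+o(1)}$ from $0$. Extrapolating $p'$ from it gives $B\le N^{c+D\eps+o(1)}$. If $D\eps<q-c$, then Lemma~\ref{L:hardy} shows that $|\partial_1^q\phi(n)|<1/2$. So \eqref{E:mod1} bounds the absolute value of $\partial_1^q\phi(n)$, and the lower bound of that lemma gives $B\le N^{(q+D)\eps+o(1)}$.

Put $\eps'=(q+D+1)\eps$ and choose an $\eps'$-interval $I'\subset I$ on which the difference of the averages is still large. As $|(p\circ a)'|\le BN^{-1+o(1)}$, all the $\eta_i\circ g$ vary negligibly on $a(I')$. Take $y_0\in a(I')$ and write $g(y_0)=g_0\gamma_0$ as in (N2). By Cramer's rule there are tame vectors $Z_j$ such that $\eta_i(\exp Z_j)$ is $1$ for $i=j$ and $0$ otherwise. Define
$$
g_1(y)=\exp\Big(\sum_i\big(\eta_i(g(y))-\eta_i(g(y_0))\big)Z_i\Big),\qquad g^*(y)=g_0^{-1}g_1(y)^{-1}g(y)\gamma_0^{-1}.
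$$
Then $g^*$ takes values in $G^*$ and $\log g^*$ has degree at most $sD$. On $a(I')$ the curve $g_1$ is negligibly close to the identity and has tame velocity. Hence $g^*$ has tame velocity there, and $\Phi(y)-F(g_0g^*(y)\Gamma)$ is negligible. Finally, $F(g_0\,\cdot)$ is invariant under $G^*_{(s)}$, because $\xi$ vanishes on this central subgroup. So $F(g_0g^*(y)\Gamma)$ is a nilcurve of type $(s-1,sD)$ on $a(I')$. This contradicts the induction hypothesis if $\eps$ is small enough.
\end{proof}

\subsection{Removing the integer part}
We use a version of the standard lifting of polynomial orbits to linear ones (compare \cite[Appendix~C]{GTZ}).

\begin{lemma}\label{L:lift}
Let $\psi$ be a tame nilsequence of degree at most $d$, and let $\chi(y)=\min(1,\norm y/\delta)$, where $\delta\in(0,1/4)$ is large.

Then $\chi(y)\psi([y])$ is a nilcurve of type $(2d,2d)$ on $\R$.
\end{lemma}
\begin{proof}
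Write $\psi(n)=F(g(n)\Gamma)$, and let $(\mathfrak g_i)$ be the filtration of the Lie algebra. The maps $y\mapsto\exp(\sum_{i=0}^d\binom yiZ_i)$ with $Z_i\in\mathfrak g_i$ form a group $P$ that contains $g$. Let $P_\Gamma$ consist of those that map $\Z$ into $\Gamma$. Put $\tilde G=P\rtimes\R$ and $\tilde\Gamma=P_\Gamma\rtimes\Z$, where the element $u^t$ of the second factor acts by $u^tpu^{-t}=p(\cdot+t)$.

Give $d/dy$ weight $1$, and give $\binom yiZ$ weight $2j-i$ when $Z\in\mathfrak g_j$ and $j\ge\max(i,1)$. This defines a filtration, so $\tilde G$ has step at most $2d$. Consider the basis formed by $d/dy$ and the $\binom yiZ$, where $Z$ runs through the Mal'cev basis of $\mathfrak g_i$. Its structure constants are rational of tame height. A polynomial maps $\Z$ into a lattice exactly when its coefficients in the binomial basis lie in that lattice. So the inclusions in (N1) pass from $\Gamma$ to $P_\Gamma$, and then to $\tilde\Gamma$ by the Baker--Campbell--Hausdorff formula. Thus $\tilde G/\tilde\Gamma$ is tame.

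Set $\tilde F(u^tp\tilde\Gamma)=\chi(t)F(p(0)\Gamma)$ for $0\le t\le1$ and $p\in P$. As $\chi(0)=\chi(1)=0$, this is well defined and has tame Lipschitz norm. The curve $y\mapsto u^yg$ has constant velocity $d/dy$, and its logarithm has degree at most $2d$. Since $u^yg\tilde\Gamma=u^{\{y\}}g(\cdot+[y])\tilde\Gamma$, we have $\tilde F(u^yg\tilde\Gamma)=\chi(y)\psi([y])$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:equi}]
Integrating Lemma~\ref{L:curve} in $\theta$ shows that the discrete and continuous averages of $\Phi\circ a$ over $I$ differ negligibly. We apply this first to $\chi$, which is a nilcurve on the circle. It follows that inserting the factor $\chi\circ a$ changes both averages of any bounded function by $O(\delta)$. Applying it next to $\chi(y)\psi([y])$, we find that the sum in $(i)$ is $O(\delta)$ for every large $\delta$. So it is negligible.

For $(ii)$, insert $\chi\circ a$ with $\delta$ a small multiple of the given correlation, and replace $a$ by its Taylor polynomial. Then $f$ has large correlation on $I$ with a tame nilsequence whose degree is bounded in terms of $a,d,\eps$. Now use Theorem~\ref{T:LSS}.
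\end{proof}

\section{Proof of Theorem~C modulo a technical result}\label{S:main}
\subsection{The inductive statement}
\begin{theorem}\label{T:weighted}
Let $\ell\ge0$, $d\in\N$, and let $\eps$ be small enough in terms of $a,\ell,d$. Let $I$ be an $\eps$-interval, $X$ a finite abelian group, $v_1,\ldots,v_\ell\in X$, and $f_1,\ldots,f_\ell$ bounded functions on $X$. Let $(\psi_x)_{x\in X}$ be a tame family of nilsequences of degree at most $d$.

Then the following quantity is negligible:
$$\E_{x\in X}\Big|\sum_y\nu_I(y)\,\psi_x(y)\prod_{j=1}^\ell f_j(x+yv_j)\Big|.$$
\end{theorem}

\begin{proof}[Deduction of Theorem~C]
Take $\psi_x=1$, fix $\eps$, and let $Q(N)$ be the supremum of the last quantity over all data with $|f_j|\le1$. It is negligible along every non-principal ultrafilter, so $Q(N)\ll\exp(-(\log N)^\gamma)$ for some $\gamma>0$. Given a system and a point $x$, apply this on $(\Z/M\Z)^\ell$, with $v_j=e_j$, to the functions $z\mapsto f_j(T_1^{z_1}\cdots T_\ell^{z_\ell}x)$, $z\in\In M^\ell$. Integrating in $x$ and letting $M\to\infty$ gives
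$$\Big\Vert\sum_y\nu_I(y)\prod_jT_j^yf_j\Big\Vert_{L^1}\le Q(N).$$
Now split $[\sqrt N,N]$ into dyadic blocks and tile each block by its $\eps$-intervals. The part of $[0,N]$ left over has length $O(N^{1-\eps})$. This proves \eqref{E:main} in $L^1$, with a smaller $\gamma$, and the $L^2$ bound follows since the functions are bounded.
\end{proof}

The technical result that we need is the following. It is proved in Section~\ref{S:PET}.

\begin{proposition}\label{P:PET}
Given $\ell,m\in\N$ and $\eps<1/100$, there exists $s\in\N$ with the following property. Let $I$ be an $\eps$-interval, $E\subset I$, and
$$V_n(x)=\prod_{i=1}^mg_i(x+[a(n+n_i)]e_{j_i}),\qquad x\in(\Z/M\Z)^\ell,$$
where the $g_i$ are bounded, $n_i=o(N)$, and $j_i\in\In\ell$. Let $J$ consist of $s$ copies of each of the measures $e_j\In{N^{c-11\eps}}$, $j\in\In\ell$.

If $\norm{\E_{n\in I}1_E(n)V_n}_{L^2}$ is large, then $\E_{n\in I}1_E(n)\norm{V_n}_J$ is large.
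\end{proposition}

For $\ell=0$, Theorem~\ref{T:weighted} is Proposition~\ref{P:equi}$(i)$. For the rest of this section let $\ell\ge1$ and assume the theorem for $\ell-1$. Choose $\eps<1/100$ so small that Proposition~\ref{P:equi} applies in degree $d$, and that the case $(\ell-1,d+1)$ applies to $\eps$-intervals and to $13\eps$-intervals. Pulling back by the maps $z\mapsto x+\sum_jz_jv_j$, we can assume that $X=(\Z/M\Z)^\ell$ and $v_j=e_j$. We drop the subscript $I$, and for $\rho\in\{\mu,\lambda,\nu\}$ we put
$$A_\rho=A_\rho(\psi;f_1,\ldots,f_\ell)=\E_x\sum_y\rho(y)\psi_x(y)\prod_jf_j(x+ye_j).$$
Since $\psi_x$ can absorb a unimodular constant, it suffices to show that $A_\nu$ is negligible.

\subsection{Structured functions}
A \emph{scale} is a number $R=N^{c-\eta}$ with fixed $\eta\in[11\eps,12\eps)$. There is no smallest scale, and between any two scales there is a third. For a list $J$ of vectors, let $\norm f_{J;R}$ be the box norm given by the measures $v\In R$, $v\in J$. We say that $f$ is \emph{large along $J$} if $\norm f_{J;R}$ is large at some scale. By (B3) it is then large at all smaller scales.

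Fix $k\in\In\ell$. Put $u_k=e_k$ and $u_j=e_k-e_j$ for $j\ne k$, and write $z\cdot u=\sum_jz_ju_j$. Let $B_d^k$ be the list with $d+1$ copies of $u_k$ and one copy of every other $u_j$. Thus $B_{d+1}^k=B_d^k\cup(e_k)$.

Let $\mathcal S_d$ be the class of products $S=S_1\cdots S_\ell$ of bounded functions on $\Z^\ell$ of the following kind. For $j\ne k$ the factor $S_j(z)$ does not depend on $z_j$. The factor $S_k(z)$ is a nilsequence of degree at most $d$ in $z_k$ for each value of the other variables, and these nilsequences form a tame family. The class is closed under products and translations. We say that $f$ \emph{correlates with $\mathcal S_d$ at scale $R$} if
$$\E_x\big|\E_{z\in\In R^\ell}f(x+z\cdot u)S^x(z)\big|$$
is large for some tame family $S^x\in\mathcal S_d$.

\begin{lemma}\label{L:inverse}
Let $f$ be bounded, $d\in\N$, and let $R>R'$ be scales.

$(i)$ If $\norm f_{B_d^k;R}$ is large, then $f$ correlates with $\mathcal S_d$ at scale $R'$.

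$(ii)$ If $f$ correlates with $\mathcal S_d$ at scale $R$, then $\norm f_{B_d^k;R'}$ is large.
\end{lemma}
\begin{proof}
For $h\sim(u_j\In R)_{j\ne k}$ put $G_{x,h}(m)=\Delta_hf(x+mu_k)$.

$(i)$ For a large proportion of $(x,h)$ the average of $\prod_\omega\mathcal C^{|\omega|}G_{x,h}(\sum_im_i^{\omega_i})$ over $m^0,m^1\in\In R^{d+1}$ is large. Fixing $m^1$ and applying the Cauchy--Schwarz inequality $d+1$ times, we see that $G_{x,h}$ has large $U^{d+1}\In{(d+1)R}$ norm. By Theorem~\ref{T:LSS}, the average $\E_{x,h,m}G_{x,h}(m)\psi_{x,h}(m)$ is large for a tame family $\psi_{x,h}$ of degree at most $d$. Fix the entries $h_j^1$ suitably, and write $h_j^0=z_ju_j$ and $m=z_k$. One factor of $G_{x,h}(m)$ is $f(x+z\cdot u)$, and each of the others is independent of some $z_j$ with $j\ne k$. So we have the required correlation over a box with sides comparable to $R$. Tile it by cubes of side $[R']$, select one, and translate $x$.

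$(ii)$ The Cauchy--Schwarz inequality, applied once for each $j\ne k$, removes the factors $S_j$. We find that for a large proportion of $(x,h)$ the function $G_{x,h}$ has large correlation on $\In R$ with a product of $2^{\ell-1}$ tame nilsequences of degree at most $d$. By Theorem~\ref{T:LSS} it has large $U^{d+1}\In R$ norm. Regard $1_{\In R}G_{x,h}$ as a function on a cyclic group of order comparable to $R$. By (B3), its box norm for $d+1$ copies of the uniform measure on $\In{R'}$ is large. The ends of $\In R$ affect this norm negligibly. Now average in $(x,h)$, and use (B3) to shorten the directions $u_j$ with $j\neq k$.
\end{proof}

The \emph{dual functions} at the index $k$ are
$$F_\rho=\sum_y\rho(y)W_y,\qquad W_y(x)=\psi_{x-yu_k}(y)\prod_{j\ne k}f_j(x-yu_j).$$
They do not involve $f_k$, and $A_\rho=\E_xf_k(x)F_\rho(x)$.

\begin{lemma}\label{L:dual}
Let $R>R'$ be scales.

$(i)$ If $f$ is bounded and $\norm{fF_\lambda}_{B_d^k;R}$ is large, then $\norm f_{B_d^k;R'}$ is large. In particular, if $A_\lambda$ is large, then $\norm{f_k}_{B_d^k;R'}$ is large.

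$(ii)$ The norm $\norm{F_\nu}_{B_{d+1}^k;R}$ is negligible.
\end{lemma}
\begin{proof}
$(i)$ By Lemma~\ref{L:inverse}, $fF_\lambda$ correlates with $\mathcal S_d$ at a scale $R''$ between $R'$ and $R$. Put $\Sigma z=z_1+\cdots+z_\ell$. For $z\in\In{R''}^\ell$, a shift by $\Sigma z$ changes $\lambda$ negligibly. Hence, up to a negligible error,
$$F_\lambda(x+z\cdot u)=\sum_y\lambda(y)\,W_{y+\Sigma z}(x+z\cdot u).$$
The vector $z\cdot u-(\Sigma z)u_j$ does not depend on $z_j$, so the function $z\mapsto W_{y+\Sigma z}(x+z\cdot u)$ belongs to $\mathcal S_d$. Selecting one $y$, we see that $f$ correlates with $\mathcal S_d$ at scale $R''$, and Lemma~\ref{L:inverse}$(ii)$ applies. The last assertion follows from $|A_\lambda|\le\norm{f_kF_\lambda}_{B_d^k;R}$.

$(ii)$ Otherwise $F_\nu$ correlates with $\mathcal S_{d+1}$ at scale $R'$. So there are $x\in X$, $S\in\mathcal S_{d+1}$, and a $13\eps$-interval $I'\subset I$ such that
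\begin{equation}\label{E:merge}
\sum_y\nu_{I'}(y)\,\E_{z\in\In{R'}^\ell}S(z)W_y(x+z\cdot u)
\end{equation}
is large. Take an integer $y_0\in a(I')$ and put $t=y-y_0$. As $|t|\le N^{c-13\eps+o(1)}$, we can replace $z$ by $z+te_k$ at a negligible cost. The expression being averaged becomes $\psi'_z(y)\prod_{j\ne k}f_j'(z+t(e_k-e_j))$, where
\begin{align*}
\psi_z'(y)&=S_k(z+(y-y_0)e_k)\,\psi_{x+z\cdot u-y_0u_k}(y),\\
f_j'(z)&=S_j(z)\,f_j(x+z\cdot u-y_0u_j).
\end{align*}
The $\psi_z'$ form a tame family of degree at most $d+1$. Embed the cube in $(\Z/3[R']\Z)^\ell$ and put $\psi_z'=0$ outside it. The case $(\ell-1,d+1)$ of Theorem~\ref{T:weighted} shows that \eqref{E:merge} is negligible, a contradiction.
\end{proof}

\subsection{Removing one direction}
\begin{lemma}\label{L:lower}
Let $F$ be $F_\mu$ or $F_\nu$, at the index $k$. Suppose that $F$ is large along $J\cup B_{d+1}^k$, where $J$ is non-empty.

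Then $F$ is large along $J\cup B_d^k$, and $f_j$ is large along $J\cup B_d^j$ for every $j\ne k$.
\end{lemma}
\begin{proof}
We work at a scale $R$ where the hypothesis holds, and let $R'$ be a smaller scale. For $h\sim J$, let $F_\rho^h=\sum_y\rho(y)\Delta_hW_y$. This is the dual function for the functions $\Delta_hf_j$ and the weights $\prod_\omega\mathcal C^{|\omega|}\psi_{x+h^\omega}$. These weights are again tame of degree at most $d$, so Lemma~\ref{L:dual} applies to $F_\rho^h$.

Up to a constant factor, $F$ is an average of functions $\pm W_y$, and $\Delta_h$ removes the signs. By Lemma~\ref{L:swap}, the quantity
\begin{equation}\label{E:inner}
\E_{h\sim J}\big|\G_{B_{d+1}^k}(F_\rho^h;\Delta_hF)\big|
\end{equation}
is large for $\rho=\mu$ or for $\rho=\lambda$. By (B2) and Lemma~\ref{L:dual}$(ii)$ these two quantities differ negligibly. So \eqref{E:inner} is large for $\rho=\lambda$.

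Consider an $h$ for which the corresponding term is large. Fix the two variables belonging to one copy of $u_k$ and apply (B2) to the remaining list $B_d^k$. It shows that $\norm{fF_\lambda^h}_{B_d^k;R}$ is large for some translate $f$ of $\overline{\Delta_hF}$. By Lemma~\ref{L:dual}$(i)$, the norm $\norm{\Delta_hF}_{B_d^k;R'}$ is large.

For the same $h$, the number $\norm{F_\lambda^h}_{L^2}^2$ is large. It is the form $A_\lambda$ for the differenced data, with $\overline{F_\lambda^h}$ in position $k$. Lemma~\ref{L:dual}$(i)$ at the index $j$ shows that $\norm{\Delta_hf_j}_{B_d^j;R'}$ is large. Both claims now follow by averaging in $h$ and using (B1) and (B3).
\end{proof}

\subsection{The initial estimate}
Lemma~\ref{L:lower} removes only coordinate directions. So we need a first estimate in which all the superfluous directions are of this kind.

\begin{lemma}\label{L:start}
There exists $s\in\N$, depending only on $a,\ell,d,\eps$, with the following property. Let $J_k$ consist of $s$ copies of each of $e_k,\ldots,e_\ell$. If $A_\mu$ is large, then $f_1$ is large along $J_1\cup B_d^1$.
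\end{lemma}
\begin{proof}
Write $f=(f_1,\ldots,f_\ell)$ and $\Delta_hf=(\Delta_hf_1,\ldots,\Delta_hf_\ell)$. Let $V_n(x)=\prod_jf_j(x+[a(n)]e_j)$ for $n\in I$, and $V_n=0$ otherwise. For $r\ge0$ and $b\in\Z^r$ put
$$
V_n^b=\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}V_{n+\omega\cdot b},\qquad U_r(f)=L^{-r}\sum_{b\in\Z^r}\E_{n\in I}\E_xV_n^b(x).
$$
Only $b\in[-L,L]^r$ contribute. By Proposition~\ref{P:equi}$(ii)$, applied for a large proportion of $x$, the number $U_r(f)$ is large for some $r\geq1$ depending only on $a,d,\eps$.

For every $r\ge1$ and every non-empty list $J$ we have the identities
\begin{align*}
U_r(f)&=L^{1-r}\sum_{b\in\Z^{r-1}}\norm{\E_{n\in I}V_n^b}_{L^2}^2,\\
\E_{h\sim J}U_{r-1}(\Delta_hf)&=L^{1-r}\sum_{b\in\Z^{r-1}}\E_{n\in I}\norm{V_n^b}_J^{2^{|J|}}.
\end{align*}
Apply Proposition~\ref{P:PET} with $m=2^{r-1}\ell$, where $E$ is the set of $n$ such that all $n+\omega\cdot b$ lie in $I$. If the first line is large, then so is the second, for a list $J$ of coordinate directions at scale $N^{c-11\eps}$. After $r$ such steps we find that $\E_{h\sim J_1}|U_0(\Delta_hf)|$ is large for a suitable $s$. A translation of $x$ gives
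$$U_0(\Delta_hf)=\E_x\sum_y\mu(y)\,\Delta_hf_1(x)\prod_{j\ge2}\Delta_hf_j(x+y(e_j-e_1)).$$
By Theorem~\ref{T:weighted} for $\ell-1$, with the constant weights $\Delta_hf_1(x)$, we can replace $\mu$ by $\lambda$. So $\E_h|A_\lambda(1;\Delta_hf)|$ is large. Lemma~\ref{L:dual}$(i)$, together with (B1) and (B3), finishes the proof.
\end{proof}

\subsection{Conclusion of the argument}
\begin{proof}[Proof of Theorem~\ref{T:weighted}]
We claim that for every $k\in\In\ell$ and all data,
\begin{equation}\label{E:control}
A_\mu\text{ is large}\quad\Longrightarrow\quad f_k\text{ is large along }J_k\cup B_d^k.
\end{equation}
For $k=1$ this is Lemma~\ref{L:start}. Assume it for some $k<\ell$, and let $A_\mu$ be large. Then the dual function $F_\mu$ at the index $k$ has large $L^2$ norm, so $A_\mu$ stays large when $f_k$ is replaced by $\overline{F_\mu}$. Hence $F_\mu$ is large along $J_k\cup B_d^k$. After $s-1$ applications of Lemma~\ref{L:lower} it is large along $J_{k+1}\cup B_{d+1}^k$. The second conclusion of that lemma now gives \eqref{E:control} for $k+1$.

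Suppose finally that $A_\nu$ is large, and let $F_\nu$ be the dual function at the index $\ell$. When $f_\ell$ is replaced by $\overline{F_\nu}$, the form $A_\nu$ stays large, so $A_\mu$ or $A_\lambda$ is large. By \eqref{E:control} in the first case, and by Lemma~\ref{L:dual}$(i)$ and (B1) in the second, $F_\nu$ is large along $J_\ell\cup B_d^\ell$. After $s-1$ applications of Lemma~\ref{L:lower} it is large along $B_{d+1}^\ell$. This contradicts Lemma~\ref{L:dual}$(ii)$.
\end{proof}

\begin{remark}
The numbers $r$ and $s$ depend on $\eps$, but the induction hypothesis was used only in degree at most $d+1$. So the choice of $\eps$ is not circular.
\end{remark}

\section{Proof of Proposition~\ref{P:PET}}\label{S:PET}
In this section we work on $(\R/M\Z)^\ell$. For a fixed $w\in\R^\ell$ let $|v|_w=\max_j|v_j|N^{-w_j}$, and let $\beta_w$ be the uniform measure on the box $\prod_j[0,N^{w_j}]$. Given $\kappa,\kappa'>0$, let $w^{(j)}$ be obtained from $w$ by adding $\kappa$ to the $j$-th coordinate and subtracting $\kappa'$ from the others.

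\subsection{A PET induction argument}
The next lemma says that if one function is smooth on a box, then it is controlled by boxes that are longer in one coordinate direction.

\begin{lemma}\label{L:PET}
Given $m\in\N$ and $\eps<1/100$, there exist $s\in\N$ and $\kappa>0$ with the following property. Let $w\in[-1,c-10\eps]^\ell$ and $\kappa'>0$ be fixed, and let $I,n_i,j_i$ be as in Proposition~\ref{P:PET}. Let $g_1,\ldots,g_m$ be bounded and $O(1)$-Lipschitz, and let $g$ be bounded and $O(1)$-Lipschitz for the norm $|\cdot|_w$. Suppose that
$$\E_{n\in I}\Big|\int g(x)\prod_{i=1}^mg_i(x+a(n+n_i)e_{j_i})\,dx\Big|$$
is large.

Then $\norm g_K$ is large, where $K$ consists of $s$ copies of each of $\beta_{w^{(1)}},\ldots,\beta_{w^{(\ell)}}$.
\end{lemma}
\begin{proof}
For a curve $\alpha$ in $\R^\ell$, let $\size(\alpha)$ be the infimum of the fixed $\rho$ such that $|\alpha^{(r)}(t)|_w\le N^{\rho-r+o(1)}$ for all fixed $r\ge1$ and all $t\asymp N$. The size of a sum is at most the larger of the two sizes. If $|h|=N^{1-\sigma+o(1)}$ with $\sigma>0$, then $\size(\partial_h\alpha)\le\size(\alpha)-\sigma$.

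A \emph{family} is a finite list of pairs $(\alpha,g_\alpha)$ for which
$$\E_{n\in I}\Big|\int\prod_\alpha g_\alpha(x+\alpha(n))\,dx\Big|$$
is large. We start from the family in the statement. It consists of $(0,g)$ and of $m$ pairs whose curves have sizes $c-w_{j_i}\in[10\eps,c+1]$. All functions that occur will be $O(N)$-Lipschitz.

{\bf Step 1: the van der Corput operation.} Choose a curve $\pi$ of the family, the \emph{pivot}, and a fixed $\sigma\in[2\eps,3\eps]$. Select for deletion the pivot and any other curves $\alpha$ with $\size(\alpha-\pi)\le-c-3$. For these, $\alpha-\pi$ varies by at most $N^{-3+o(1)}$ on $I$. So after translating $x$ by $-\pi(n)$, the product of their functions is independent of $n$, up to a negligible error. Remove this product by the Cauchy--Schwarz inequality, and apply van der Corput's inequality with shifts $|h|\le N^{1-\sigma}$. A large proportion of the shifts give a large average, so we can select one with $|h|=N^{1-\sigma+o(1)}$. Translating back, we get a new family in which each undeleted pair $(\alpha,g_\alpha)$ has two \emph{descendants},
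$$(\alpha,g_\alpha)\qquad\text{and}\qquad(\alpha+\partial_h(\alpha-\pi),\ \overline{g_\alpha}).$$
The maximal size does not increase.

{\bf Step 2: removing marked pairs.} Suppose that some pairs are marked and that descendants inherit the marks. A \emph{ball of radius $\rho$} is a set of the form $\{\alpha\colon\size(\alpha-\alpha_0)\le\rho\}$. We claim that a ball can be cleared of marked curves by operations whose pivots are marked curves in that ball and which delete only marked pairs. The number of operations is bounded in terms of $\rho,c,\eps$ and the length of the family, whatever values of $\sigma$ are used.

If $\rho\le-c-3$, one operation suffices. Otherwise assume the claim for radius $\rho-2\eps$, and partition the ball into balls of that radius. Consider an operation with pivot in the big ball. A descendant of $\alpha$ differs from $\alpha$ by a curve of size at most $\size(\alpha-\pi)-2\eps$. So descendants of a curve in the big ball lie in the same small ball as that curve, and descendants of a curve outside it stay outside. We can therefore clear the small balls that contain marked curves one after another, and a ball without marked curves never acquires any. This proves the claim.

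Taking $\rho=c+1$ we can remove all marked pairs; call this a \emph{round}. In the first round we mark every pair except $(0,g)$. After it, all functions are $g$ or $\bar g$. In each later round we mark the curves of size greater than $10\eps$. If the maximal size before such a round is $\rho$, then after it the maximal size is at most $\max(10\eps,\rho-2\eps)$. So after boundedly many rounds all sizes are at most $10\eps$. Throughout, the family has at most $s$ pairs, where $s$ depends only on $m,c,\eps$. Put $\kappa=\eps/(10s)$.

{\bf Step 3: choosing the shifts.} Call a curve $\alpha$ of size $\rho$ \emph{axial}, with axis $j$, if
$$|\alpha_j^{(r)}(t)|=N^{w_j+\rho-r+o(1)}\quad(r\ge1,\ t\asymp N),\qquad\size(\alpha-\alpha_je_j)\le\rho-2\kappa.$$
The $m$ initial curves are axial by Lemma~\ref{L:hardy}$(i)$. If $\pi$ is axial, then the mean value theorem shows that $\partial_h\pi$ is axial of size $\size(\pi)-\sigma$. The sum or difference of two axial curves whose sizes differ by at least $2\kappa$ is axial and has the larger size.

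In each operation we choose $\sigma$ so that $\size(\pi)-\sigma$ is at distance at least $2\kappa$ from the sizes of all current curves. This excludes a set of measure at most $4\kappa s<\eps$, so it is possible. The new descendant of $\alpha$ is $\alpha(\cdot+h)-\partial_h\pi$. If $\alpha$ is axial, this curve is axial of size at least $\size(\alpha)$. If $\alpha=0$, it is axial of size $\size(\pi)-\sigma$. By induction, all marked curves have size at least $10\eps$, and all curves apart from that of the pair $(0,g)$ are axial of size at least $7\eps$.

{\bf Step 4: linearization.} The final family consists of $(0,g)$ and fewer than $s$ axial curves $\alpha_i$ with sizes in $[7\eps,10\eps]$, each carrying $g$ or $\bar g$. Pass to a $6\eps$-interval $[n',n'+L')\subset I$ on which the average is still large, and put $v_i=\alpha_i'(n')$. On this interval
$$|\alpha_i(n)-\alpha_i(n')-(n-n')v_i|_w\le N^{10\eps-12\eps+o(1)}.$$
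Since $g$ is $O(1)$-Lipschitz for $|\cdot|_w$, we can replace the curves by their tangent lines. Let $H_i=[N^\kappa/|v_i|_w]$. Then $N^{1-10\eps}\le H_i\le N^{1-7\eps+\kappa+o(1)}$, so $H_i/L'$ is negligible. By Lemma~\ref{L:linear}, $\E_h|\int\Delta_hg|$ is large for $h\sim(v_i\In{H_i})_i$.

Let $j$ be the axis of $\alpha_i$, and measure distances in $|\cdot|_w$. The progression $v_i\In{H_i}$ has negligible steps. It has length $N^\kappa$ in the direction $e_j$, up to a negligible error, and extends at most $N^{-\kappa+o(1)}$ in the other directions. So it can be coupled with a translate of $\beta_{w^{(j)}}$ at negligible distance, and we can replace it by $\beta_{w^{(j)}}$. Finally we use (B1) to add the missing members of $K$, of which there is at least one.
\end{proof}

\subsection{Induction on scales}
\begin{proof}[Proof of Proposition~\ref{P:PET}]
We first remove the integer parts. By the triangle inequality we can replace $E$ by one of boundedly many subsets, and so assume that $|\{a(n+n_i)\}-\theta_i|\le1/16$ on $E$ for some numbers $\theta_i$. Let $\varphi\colon\R^\ell\to[0,1]$ be a fixed Lipschitz function that equals $1$ on $[-\frac18,\frac18]^\ell$ and is supported in $[-\frac14,\frac14]^\ell$. On $(\R/M\Z)^\ell$ define
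$$
\tilde g_i(x)=\sum_{z\in\Z^\ell}g_i(z)\varphi(x-z-\theta_ie_{j_i}),\qquad\tilde V_n(x)=\prod_i\tilde g_i(x+a(n+n_i)e_{j_i}).
$$
For $n\in E$, $z\in\Z^\ell$, and $t\in[-\frac12,\frac12)^\ell$ we have
\begin{equation}\label{E:tensor}
\tilde V_n(z+t)=V_n(z)\Phi_n(t),
\end{equation}
where $0\le\Phi_n\le1$ and $\Phi_n=1$ on $[-\frac1{16},\frac1{16}]^\ell$. So $F=\E_{n\in I}1_E(n)\tilde V_n$ has large $L^2$ norm. As $F$ is $O(1)$-Lipschitz, $\norm F_{\beta_w}$ is large for $w=(-\frac12,\ldots,-\frac12)$.

Let $\kappa$ be given by Lemma~\ref{L:PET}, and put $T=\ell\lceil(c+2)/\kappa\rceil$ and $\kappa'=1/(2T)$. We claim that for $w\in[-1,c-10\eps]^\ell$ and every list $J'$,
\begin{equation}\label{E:grow}
\norm F_{J'\cup(\beta_w)}\text{ is large}\quad\Longrightarrow\quad\norm F_{J'\cup K}\text{ is large},
\end{equation}
where $K$ is the list in Lemma~\ref{L:PET}. Indeed, by Lemma~\ref{L:swap} the quantity
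$$
\E_{h\sim J'}\E_{n\in I}\Big|\int g^h\cdot\Delta_h\tilde V_n\,dx\Big|,\qquad g^h(x)=\E_{b,b'\sim\beta_w}\overline{\Delta_hF}(x+b'-b),
$$
is large. The function $g^h$ is $O(1)$-Lipschitz for $|\cdot|_w$, and $\Delta_h\tilde V_n$ has the same form as $\tilde V_n$, with the same $m$. By Lemma~\ref{L:PET}, $\E_h\norm{g^h}_K$ is large. The triangle inequality gives $\norm{g^h}_K\le\norm{\Delta_hF}_K$, and \eqref{E:grow} follows from (B1).

Starting from $w=(-\frac12,\ldots,-\frac12)$, apply \eqref{E:grow} as long as the list contains a measure $\beta_w$ with all $w_j\le c-10\eps$. During $T$ generations no coordinate falls below $-1$. In a line of descent of length $T$, some coordinate would be raised at least $(c+2)/\kappa$ times and so exceed $c$. Hence the process stops within $T$ generations. The final list has bounded length, and each of its members $\beta_w$ has $w_j>c-10\eps$ for some $j$. By (B3) we can replace that member by $e_j\In{N^{c-11\eps}}$.

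Thus $\norm F_J$ is large for a list $J$ as in the statement. This list involves only integer shifts, so \eqref{E:tensor} gives
$$\norm F_J\le\E_{n\in I}1_E(n)\norm{\tilde V_n}_J\le\E_{n\in I}1_E(n)\norm{V_n}_J.$$
This completes the proof of Proposition~\ref{P:PET}, and with it that of Theorem~C.
\end{proof}

\section{Proof of Theorems A, B, and D}\label{S:apps}
From now on limits and the word ``large'' have their usual meaning. Let $w_N(y)$ be $1/N$ times the measure of $\{t\in[0,N]\colon[a(t)]=y\}$. The derivative $a'$ is eventually increasing, and $xa'(x)/a(x)\to c$. So for a suitable constant $y_0$ the weight $w_N$ is non-increasing on $[y_0,a(N)-1]$, and there
\begin{equation}\label{E:weight}
w_N(y)\ge\frac1{Na'(N)}\gg\frac1{a(N)}.
\end{equation}
Given $Y\asymp a(N)$ and functions $f_0,\ldots,f_\ell$ on $\Z^D$, put
$$C(y)=Y^{-D}\sum_{m\in\In Y^D}f_0(m)\prod_{j=1}^\ell f_j(m+yv_j).$$
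Apply Theorem~C to the translations by $v_j$ on $(\Z/M\Z)^D$, where $M$ is a sufficiently large constant times $Y$. If the $f_j$ are bounded by $1$ at the points involved, we get
\begin{equation}\label{E:count}
\frac1N\sum_{n=1}^NC([a(n)])=\sum_yw_N(y)C(y)+O\big(\exp(-(\log N)^\gamma)\big).
\end{equation}

\begin{lemma}\label{L:many}
There exists $\gamma_1>0$ such that the following holds for all large $Y$. Suppose that $E\subset\In Y^D$ contains $\{m,m+yv_1,\ldots,m+yv_\ell\}$ for at least $Y^{D+1}\exp(-(\log Y)^{\gamma_1})$ pairs $(m,y)$ with $y\in\N$.

Then $E$ contains a pattern with difference $[a(n)]$ for some $n\ge\log Y$.
\end{lemma}
\begin{proof}
Let $N$ be the least integer with $a(N)\ge Y+1$, and take $f_j=1_E$ and $\gamma_1=\gamma/2$. By \eqref{E:weight} and \eqref{E:count}, the average of $C([a(n)])$ is $\gg\exp(-(\log Y)^{\gamma_1})$. The terms with $n<\log Y$ contribute at most $(\log Y)/N$.
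\end{proof}

\begin{proof}[Proof of Theorem~A]
$(i)$ Take $D=1$, $v_j=j$, $f_j=\Lambda$, and $Y=a(N)$. Since $\Lambda\ll\log N$ at the points involved, \eqref{E:count} holds with error $o(1)$. The asymptotic formula of Green, Tao, and Ziegler for linear patterns in the primes (\cite{GT2}, \cite{GT3}, \cite{GTZ}) gives
$$\sum_{1\le y\le uY}C(y)=(\mathfrak Su+o(1))Y\qquad\text{for each }u\in(0,1].$$
Fix $\eta>0$. Uniformly for $\eta Y\le y\le Y-1$ we have $w_N(y)\sim(cY)^{-1}(y/Y)^{1/c-1}$. So these $y$ contribute $\mathfrak S(1-\eta^{1/c})+o(1)$ to $\sum_yw_N(y)C(y)$.

The upper bound sieve gives $C(y)\ll\prod_{p\mid y}(1+1/p)^{\ell+1}$ for $1\le y\le Y$, and the right side has bounded mean on every initial interval. By monotonicity of $w_N$ and partial summation, the range $y_0\le y<\eta Y$ contributes $O(\eta^{1/c})+o(1)$. The boundedly many remaining $y$ contribute $o(1)$. Now let $\eta\to0$.

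$(ii)$ Cook, Magyar, and Titichetrakun (\cite[Theorem~1.2]{CMT}) proved the following. If $\Delta\subset\Z^r$ is an $r$-dimensional simplex, then a subset of $(\PP\cap\In Y)^r$ of relative density at least $\alpha$ contains $\gg_{\alpha,\Delta}Y^{r+1}(\log Y)^{-O_\Delta(1)}$ sets of the form $x+y\Delta$.

Choose $r$ and a simplex $\Delta$ with a vertex at $0$ whose projection to $\Z^D$ contains all the vectors $\pm v_j$. Let $E\subset\PP^D$ have positive relative upper density, and apply the quoted result to $(E\times\PP^{r-D})\cap\In Y^r$. A pair $(m,y)$ is the projection of at most $Y^{r-D}$ pairs $(x,y)$. We discard $y=0$, and by symmetry we can take $y>0$. So $E\cap\In Y^D$ contains $\gg Y^{D+1}(\log Y)^{-O(1)}$ patterns for arbitrarily large $Y$, and Lemma~\ref{L:many} applies.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We use the averaging argument of Varnavides. Let $K=[\exp((\log Y)^{\gamma_1/2})]$, and let $E\subset\In Y^D$ have density greater than $4\delta(K)$; we can assume that $Y\in\N$. For $r\le Y/K^2$ consider the grids $x+r\In K^D$ with $x\in\Z^D$. At most $2Y^D$ of them meet $E$, and the densities of $E$ in them add up to $|E|$. So in at least $2\delta(K)Y^D\ge(Y/K)^D$ grids the density exceeds $\delta(K)$, and in each of these $E$ contains a pattern. A given pair $(m,y)$ arises from at most $K^{D+1}$ pairs $(x,r)$. Hence $E$ contains $\gg Y^{D+1}K^{-2D-3}$ patterns, and Lemma~\ref{L:many} applies.
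\end{proof}

\begin{proof}[Proof of Theorem~D]
The right side of \eqref{E:main} is summable along $N_i=[e^{\sqrt i}]$, so the difference in \eqref{E:main} tends to $0$ almost everywhere along this sequence. Since $N_{i+1}/N_i\to1$ and the functions are bounded, it tends to $0$ almost everywhere as $N\to\infty$.

It remains to compare the means of $b(a(t))$ and $b(t)$, where $b(t)=\prod_jf_j(T_j^{[t]}x)$. The means of a bounded function over $[0,N]$ converge to $z$ if and only if the upper limit of the distance from $z$ to its mean over $[N,(1+\eta)N]$ tends to $0$ with $\eta$. By Lemma~\ref{L:hardy}$(i)$, the function $a$ maps this interval onto $[a(N),((1+\eta)^c+o(1))a(N)]$, and $a'$ is constant on it up to a factor $1+O(\eta)$. So the mean of $b\circ a$ over the first interval and the mean of $b$ over the second differ by $O(\eta)$. Hence the criterion holds for $b\circ a$ exactly when it holds for $b$.
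\end{proof}

\end{document}
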